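\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{$S^n\times S^n$ and Positive Curvature Almost Everywhere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Riemannian manifold is called almost positively curved if all its sectional
curvatures are positive on an open dense set of points. We prove that
$S^n\times S^n$ has this property for every $n\geq 2$, with metrics arbitrarily
close to the product metric, and we determine all of their zero curvature
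planes. The metrics descend to $S^n\times\mathbb{RP}^n$, which for odd $n$
carries no metric of strictly positive curvature.
\end{abstract}

\section{Introduction}\label{sec1}

Let $M$ be a compact Riemannian manifold of nonnegative sectional curvature.
It is {\it quasi--positively curved} if all tangent planes at some point have
positive curvature, and {\it almost positively curved} if such points are dense.
\smallskip

When $M$ is obtained from a compact Lie group, its zero curvature planes come
from commuting pairs in the Lie algebra. M. Xu and J. A. Wolf \cite{XW} showed
that making these planes positive is not enough. Their metrics on
$\mathrm{Sp}(2)/\mathrm{U}(1)$ are positive on every commuting pair, and yet an
argument of B. Wilking finds another plane of nonpositive curvature. The
classification of positively curved homogeneous metrics is now settled
\cite{WZ}. The problem that remains is how much positive curvature the excluded
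coset spaces can carry once the metric is allowed to be inhomogeneous. Products
of two spheres are the basic test.
\smallskip

Following the example of P. Petersen and F. Wilhelm \cite{PW}, Wilking
\cite{W1} constructed infinite families of almost positively curved manifolds.
The products of spheres among them are $S^2\times S^3$ and $S^6\times S^7$.
S. Brendle and P. K. Hung \cite{BH} recently found a positively curved metric on
$S^2\times S^2$. Metrics on $S^2\times S^3$, $S^3\times S^3$ and $S^7\times S^7$
followed (\cite{GFL1}, \cite{GFL2}, \cite{P2}). These results concern special
dimensions. For $n\neq 2,3,7$ we have not found even a quasi--positively curved
metric on $S^n\times S^n$ in the literature. Our main theorem treats all $n$ at
once.

\begin{theorem}\label{main}
Let $n\geq2$, let $e\in\mathbb{R}^{n+1}$ be a unit vector, and let its
stabilizer $\mathrm{O}(n)$ act diagonally on $M=S^n\times S^n$. Arbitrarily
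$C^\infty$--close to the product metric there are metrics of nonnegative
sectional curvature on $M$, invariant under $\mathrm{O}(n)$ and under
$\iota(x,y)=(x,-y)$, whose zero curvature planes are exactly the tangent planes
of the following tori:
\begin{description}
\item{\rm (1)} $C\times C$, where $C$ is a great circle through $e$;
\item{\rm (2)} $C\times C'$, where $C$ and $C'$ are great circles in orthogonal
$2$--planes.
\end{description}
In particular, all sectional curvatures at $(x,y)$ are positive when
$\la x,y\ra\neq0$ and $x,y,e$ are linearly independent. Thus $S^n\times S^n$ is
almost positively curved.
\end{theorem}

We start from the Cheeger deformation \cite{Ch} of the product metric by the
diagonal action of $\mathrm{SO}(n+1)$, which M. M\"uter \cite{Mu} studied for
$n=2$. Its zero curvature planes correspond to commuting pairs of decomposable
bivectors, and there are two kinds. Proportional pairs occur at every point.
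Pairs lying in orthogonal planes occur only over a hypersurface, and only for
$n\geq3$. We make most planes of the first kind positive by letting the coupling
between the two factors vary with $\la e,x\ra$. This alone would produce negative
curvature on nearby planes, which is the phenomenon of \cite{XW}. The main point
is a correction term that prevents this and leaves every torus of the second
kind flat and totally geodesic.
\smallskip

The plan of perturbing the Cheeger--M\"uter metric and expanding the minimal
curvature is that of \cite{BH}. Perturbations adapted to the first projection of
$S^2\times S^2$ are used in \cite{CGS} and \cite{P1}, and we claim nothing new for
$n=2$. Following planes of covectors, rather than of vectors, goes back to
\cite{Mu} and \cite{HT}. The quantity $|f|^2-|f'|^2$ in Section \ref{sec4} comes
from the work of M. Strake and G. Walschap \cite{SW} on connection metrics.
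\smallskip

We do not obtain strictly positive curvature. Proposition \ref{prop-2} in
Section \ref{sec5} shows that for $n\geq 3$ this is impossible with the symmetry
of Theorem \ref{main}.

\section{The Basic Setup for $S^n\times S^n$}\label{sec2}

We identify $\mathfrak{so}(n+1)$ with $\Lambda^2\mathbb{R}^{n+1}$, with its
standard inner product, by $(u\wedge v)w=\la u,w\ra v-\la v,w\ra u$. We write
$\xi(u,v)=\la\xi,u\wedge v\ra=\la\xi u,v\ra$.
A covector at $(x,y)\in M$ is a pair $(p,q)$ with $p\perp x$ and $q\perp y$. Put
$$\mu=x\wedge p,\quad \nu=y\wedge q,\quad
\rho=\la x,y\ra,\quad k=\la x,q\ra,\quad l=\la y,p\ra.$$
Then
\begin{equation}\label{nux}
\nu x=\rho q-ky\qquad\mbox{and}\qquad
\la\mu,\nu\ra=\la p,\nu x\ra=\rho\la p,q\ra-kl .
\end{equation}

A metric will be given by its {\it cometric} $\cH$, the dual quadratic form on
$T^*M$. For covectors $\alpha$ and $\beta$, let $R_\cH(\alpha,\beta)$ be the
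unnormalized sectional curvature of the two dual vectors. Note that
$R_{\lambda\cH}=\lambda^3R_\cH$. If a compact group acts isometrically, with
moment map $m$, then O'Neill's formula gives Cheeger's inequality \cite{Ch}
\begin{equation}\label{cheeger}
R_{\cH+t|m|^2}(\alpha,\beta)\geq R_\cH(\alpha,\beta)
+\tfrac14t^3\,|[m(\alpha),m(\beta)]|^2\qquad(t>0).
\end{equation}
The product cometric is $\cH_0=|p|^2+|q|^2$, and the diagonal action of
$\mathrm{SO}(n+1)$ has $m=\mu+\nu$.
\smallskip

The zero curvature planes of the product metric are spanned by pairs $(X,0)$ and
$(0,V)$. We parametrize them by the points $\sigma=(x,X,y,V)$ of
$\cN=T^1S^n\times T^1S^n$, on which we fix a Riemannian metric. Let
$(\cdot)^\perp$ be the projection onto $\mathrm{span}\{x,X\}^\perp$, and set
$$\xi=y\wedge V,\quad s=\xi(x,X),\quad a=(\xi X)^\perp,\quad b=(\xi x)^\perp,
\quad r=|e^\perp|.$$
Let $\partial_1$ and $\partial_2$ generate the geodesic flows of the two factors
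of $\cN$. A prime will denote $\partial_1$. Thus $x'=X$, $X'=-x$, and
\begin{equation}\label{flow}
s'=0,\qquad a'=-b,\qquad b'=a,\qquad (e^\perp)'=0 .
\end{equation}

If $\varphi_1,\varphi_2$ are the principal angles between
$\mathrm{span}\{x,X\}$ and $\mathrm{span}\{y,V\}$, then
$$|[x\wedge X,\xi]|^2=|a|^2+|b|^2
=\cos^2\varphi_1\sin^2\varphi_2+\sin^2\varphi_1\cos^2\varphi_2 .$$
So the commuting pairs form a disjoint union $\cZ=\cZ_1\cup\cZ_2$. On $\cZ_1$ the
two planes coincide, and on $\cZ_2$ they are orthogonal. Both sets are invariant
under the two flows, and $\cZ_2$ is empty when $n=2$. The same formula shows that
\begin{equation}\label{dist}
\mathrm{dist}(\sigma,\cZ)\leq \mathrm{const}\cdot|[x\wedge X,\xi]| .
\end{equation}
The covectors $(p_1X,p_2V)$ with $\sigma\in\cZ_2$ lie in
$$\Sigma=\{\rho=k=l=\la p,q\ra=0\}\subset T^*M .$$

A quadratic form $h$ on $T^*M$ defines functions $h_{ij}=h_{ji}$ on $\cN$ by
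$h(p_1X,p_2V)=\sum h_{ij}p_ip_j$. We put
\begin{equation}\label{L}
L(h)=\tfrac12\bigl(\partial_1^2h_{22}+\partial_2^2h_{11}
-2\partial_1\partial_2h_{12}\bigr).
\end{equation}
The plane $\sigma$ is tangent to a flat totally geodesic torus of the product
metric. By the Gauss equation for that torus, $L(h)(\sigma)$ is the first
variation of the sectional curvature of $\sigma$ when $\cH_0$ is varied in the
direction $h$.
\smallskip

The next lemma provides the correction term. A function {\it vanishes to second
order} on a set if both the function and its differential vanish there.

\begin{lemma}\label{lemma-W}
There is a smooth quadratic form $W$ on $T^*M$, invariant under $\mathrm{O}(n)$
and $\iota$, such that
\begin{description}
\item{\rm (1)} $W=0$ whenever $x,y,p,q$ lie in a common $2$--plane;
\item{\rm (2)} $W$ vanishes to second order on $\Sigma$;
\item{\rm (3)} $L(W)-s\la a,e\ra$ vanishes to second order on $\cZ_1$.
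\end{description}
\end{lemma}

\begin{proof}
We begin with
$$W_0=2\bigl\la\nu x,\ \nu(e-\la e,x\ra x)\bigr\ra .$$
It does not involve $p$, so $(W_0)_{11}=(W_0)_{12}=0$. Since $\xi x=sX+b$ and
$e-\la e,x\ra x=\la e,X\ra X+e^\perp$, we have
$$(W_0)_{22}=-2s\la a,e\ra+2\la e,X\ra\la a,b\ra+2\la\xi e^\perp,b\ra .$$
On $\cZ_1$ the vectors $a$, $b$ and $\xi e^\perp$ vanish, so the last two terms
vanish to second order. This property is preserved by $\partial_1$ and
$\partial_2$, which are tangent to $\cZ_1$. As $a''=-a$, the form $W_0$ satisfies
(3). It does not satisfy (2), and we now modify it near $\rho=0$.
\smallskip

Where $|\rho|<1$, let a bar denote the projection onto
$\mathrm{span}\{x,y\}^\perp$. Then
\begin{equation}\label{split}
p=\bar p+\frac{l\,(y-\rho x)}{1-\rho^2},\qquad
q=\bar q+\frac{k\,(x-\rho y)}{1-\rho^2}.
\end{equation}
So $k,l,\bar p,\bar q$ are linear coordinates on the cotangent space. Every
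quadratic form splits into parts of types $(2,0)$, $(1,1)$ and $(0,2)$, according
to the degrees in $(k,l)$ and in $(\bar p,\bar q)$. From (\ref{nux}) and
(\ref{split}),
\begin{equation}\label{W0}
W_0=2k\la e,\bar q\ra+2\rho\,\la e,y-\rho x\ra\,|\bar q|^2 .
\end{equation}

Let a dot denote differentiation along the geodesic flow of the product metric,
so that $\dot x=p$, $\dot p=-|p|^2x$, $\dot y=q$, $\dot q=-|q|^2y$ and
$\dot\rho=k+l$. By (\ref{split}), the component of $\dot{\bar p}$ orthogonal to
$x$ and $y$ is $l(\rho\bar p-\bar q)/(1-\rho^2)$. Its inner products with $x$ and
$y$ are $-|\bar p|^2$ and $-\la\bar p,\bar q\ra$. The same reasoning applies to
$\bar q$. Hence, modulo forms of type $(0,2)$,
$$\la e,\dot{\bar p}\ra\equiv\frac{l\,\la e,\rho\bar p-\bar q\ra}{1-\rho^2},
\qquad
\la e,\dot{\bar q}\ra\equiv\frac{k\,\la e,\rho\bar q-\bar p\ra}{1-\rho^2}.$$
Choose a smooth even function $\chi$, supported in $(-\frac12,\frac12)$ and equal
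to $1$ near $0$, and set
$$S=\chi(\rho)\,\la e,\bar p+\rho\bar q\ra .$$
Then $\dot S$ has no part of type $(2,0)$. At $\rho=0$ its part of type $(1,1)$ is
$$-l\la e,\bar q\ra+(k+l)\la e,\bar q\ra=k\la e,\bar q\ra .$$
Let $T$ be the part of type $(0,2)$ of $W_0-2\dot S$, and define
$$W=W_0-2\dot S-\chi(\rho)\,T .$$
This form is smooth on all of $M$ and has the required invariance.
\smallskip

By (\ref{W0}), $W$ has no part of type $(2,0)$. This gives (1) where $|\rho|<1$,
and hence everywhere by continuity. Near $\rho=0$ the form $W$ is of type $(1,1)$,
and it vanishes at $\rho=0$. So it is a smooth combination of $\rho k$ and
$\rho l$, which gives (2).

For (3), write $S(p_1X,p_2V)=S_1p_1+S_2p_2$. Then
$(\dot S)_{ij}=\frac12(\partial_iS_j+\partial_jS_i)$, so $L(\dot S)=0$. The
functions $(\chi T)_{ij}$ are quadratic in $\bar X$ and $\bar V$, which vanish on
$\cZ_1$. So $L(\chi T)$ vanishes to second order there, and $W$ inherits (3) from
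$W_0$.
\end{proof}
\smallskip

For small real $t$ and $\delta$, let $g_{t,\delta}$ be the metric with cometric
\begin{equation}\label{metric}
\cH_{t,\delta}=|p+\psi\,\nu x|^2+|q|^2-t^2|\nu x|^2+t\delta\,W,
\qquad \psi=t+\delta\la e,x\ra .
\end{equation}
It is invariant under $\mathrm{O}(n)$ and $\iota$. For $\delta=0$ we recover the
Cheeger deformation,
\begin{equation}\label{delta0}
\cH_{t,0}=\cH_0+2t\la\mu,\nu\ra=(1-t)\cH_0+t\,|\mu+\nu|^2 .
\end{equation}

\section{Proof of the Main Theorem}\label{sec3}

Throughout, $c>0$ and $C>0$ are constants, possibly changing from line to line,
that do not depend on $\sigma$, $t$ or $\delta$.
\smallskip

Let $\sigma=(x,X,y,V)\in\cN$. Given $Y\perp x,X$ and $U\perp y,V$, let $\alpha$
and $\beta$ be the covectors at $(x,y)$ for which
\begin{equation}\label{planes}
(p+\psi\,\nu x,\ q)=(X,U)\qquad\mbox{and}\qquad(p+\psi\,\nu x,\ q)=(Y,V)
\end{equation}
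respectively. Denote by $K(\sigma,Y,U,t,\delta)$ the sectional curvature of
$g_{t,\delta}$ on the plane dual to $\mathrm{span}\{\alpha,\beta\}$. For the
product metric,
$$K(\sigma,Y,U,0,0)=\frac{|Y|^2+|U|^2}{(1+|Y|^2)(1+|U|^2)} .$$
Fix a small $\epsilon>0$. For all sufficiently small $t$ and $\delta$, the
function $K$ is strictly convex on the ball $|Y|^2+|U|^2\leq\epsilon^2$ and has a
unique critical point there. By the implicit function theorem,
$$F(\sigma,t,\delta)=\min_{|Y|^2+|U|^2\leq\epsilon^2}K(\sigma,Y,U,t,\delta)$$
is smooth. We write $dF$ for its differential in $\sigma$.

At $t=\delta=0$ the planes (\ref{planes}) with $|Y|^2+|U|^2<\epsilon^2$ form a
neighborhood of the set of zero curvature planes. By compactness, every plane not
of this form has positive curvature when $t$ and $\delta$ are small. So it
suffices to study the sign of $F$.

\begin{lemma}\label{lemma-0}
For small $t>0$ we have $F(\sigma,t,0)\geq c\,t^3\,\mathrm{dist}(\sigma,\cZ)^2$.
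\end{lemma}

\begin{proof}
Put $Y_1=Y-tb$. When $\delta=0$,
$$\alpha=(X-t(y\wedge U)x,\ U),\qquad\beta=(Y_1-tsX,\ V).$$
Therefore
$$R_{\cH_0}(\alpha,\beta)\geq c\,(|Y_1|^2+|U|^2),\qquad
[m(\alpha),m(\beta)]=[x\wedge X,\xi]+O(|Y_1|+|U|).$$
By (\ref{cheeger}) and (\ref{delta0}), $K\geq c\,t^3|[x\wedge X,\xi]|^2$. Now
apply (\ref{dist}).
\end{proof}
\smallskip

The effect of $\delta$ at the commuting pairs is described by the following
lemma.

\begin{lemma}\label{lemma-1}
Let $t$ and $\delta$ be small. If $\sigma\in\cZ_1$, then
\begin{eqnarray}
|F(\sigma,t,\delta)-\tfrac14\delta^2r^2|&\leq&
C\,\delta^2r^2\,(|t|+|\delta|),\label{value}\\
|dF(\sigma,t,\delta)|&\leq& C\,|\delta|\,r\,(t^2+|\delta|).\label{gradient}
\end{eqnarray}
If $\sigma\in\cZ_2$, or if $\sigma\in\cZ_1$ and $r=0$, then $F=0$ and $dF=0$ at
$(\sigma,t,\delta)$, and the minimum defining $F$ is attained at the tangent plane
$\mathrm{span}\{(X,0),(0,V)\}$.
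\end{lemma}

It is essential that (\ref{gradient}) contains $t^2$ rather than $t$, and this is
what $W$ achieves. We defer the proof of Lemma \ref{lemma-1} to Section
\ref{sec4} and first deduce Theorem \ref{main}.
\smallskip

Take $t>0$ small and $\delta=t^4$. Given $\tilde\sigma\in\cN$, let $\sigma$ be a
nearest point of $\cZ$ and let $D$ be the distance between them. The function
$F(\cdot,t,\delta)-F(\cdot,t,0)$ has $C^2$--norm at most $C\delta$. By Lemma
\ref{lemma-1}, $F(\cdot,t,0)$ vanishes to second order at $\sigma$. So Taylor's
formula and Lemma \ref{lemma-0} give
\begin{eqnarray*}
F(\tilde\sigma,t,\delta)&\geq&
ct^3D^2-C\delta D^2+F(\sigma,t,\delta)-|dF(\sigma,t,\delta)|\,D\\
&\geq&\tfrac12ct^3D^2+F(\sigma,t,\delta)-|dF(\sigma,t,\delta)|\,D .
\end{eqnarray*}
If $\sigma\in\cZ_2$, the last two terms are zero and
$F(\tilde\sigma,t,\delta)\geq\frac12ct^3D^2$.

If $\sigma\in\cZ_1$, write $r=r(\sigma)$. Then (\ref{value}) gives
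$F(\sigma,t,\delta)\geq\frac18\delta^2r^2$, and (\ref{gradient}) gives
$$|dF(\sigma,t,\delta)|\,D\leq2Ct^2\delta rD
\leq\tfrac1{16}\delta^2r^2+16C^2t^4D^2 .$$
For small $t$ it follows that
$$F(\tilde\sigma,t,\delta)\geq\tfrac14ct^3D^2+\tfrac1{16}\delta^2r^2 .$$

Thus $F\geq0$, and $F$ vanishes exactly on $\cZ_2$ and on $\cZ_1\cap\{r=0\}$. The
minimum defining $F$ is attained only once. By the last statement of Lemma
\ref{lemma-1}, the zero curvature planes of $g_{t,t^4}$ are therefore those listed
in Theorem \ref{main}. Finally, $g_{t,t^4}$ converges smoothly to the product
metric as $t\to0$. This proves the theorem.

\section{Proof of Lemma \ref{lemma-1}}\label{sec4}

We will use the following standard fact.

\begin{lemma}\label{lemma-flat}
Sectional curvature, as a function on the Grassmann bundle of tangent planes,
vanishes to second order at the tangent planes of a flat totally geodesic surface.
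\end{lemma}

\begin{proof}
By the Gauss and Codazzi equations, the curvature tensor $R$ vanishes whenever
three of its arguments are tangent to the surface. This accounts for the value,
and for variations of the plane at a fixed point. The tangent bundle of the
surface is parallel along it, so the same components of $\nabla_ZR$ vanish for
tangent $Z$. The second Bianchi identity then gives
$(\nabla_NR)(Z_1,Z_2,Z_2,Z_1)=0$ for tangent $Z_1,Z_2$ and arbitrary $N$.
\end{proof}
\smallskip

Consequently, suppose that the plane (\ref{planes}) with $Y=U=0$ is tangent to a
flat totally geodesic surface of $g_{t,\delta}$. Then $Y=U=0$ is the critical
point defining $F$, and both $F$ and $dF$ vanish at $(\sigma,t,\delta)$. We
distinguish three cases.
\begin{description}
\item{\bf Case I}. $\sigma\in\cZ_2$.
\item{\bf Case II}. $\sigma\in\cZ_1$, and $r=0$ or $\delta=0$.
\item{\bf Case III}. $\sigma\in\cZ_1$, with $r$ and $\delta$ arbitrary.
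\end{description}

{\em Proof of Lemma \ref{lemma-1} in Case I}. We have
$$\cH_{t,\delta}-\cH_0=2\psi\la p,\nu x\ra+(\psi^2-t^2)|\nu x|^2+t\delta W .$$
By (\ref{nux}) and Lemma \ref{lemma-W}(2), this vanishes to second order on
$\Sigma$. Hence the two cometrics have the same values and the same Hamiltonian
vector fields on $\Sigma$.

Consider the product of the two great circles determined by $\sigma$. The
covectors of the product geodesics in this torus stay in $\Sigma$. These curves
are therefore geodesics of $g_{t,\delta}$, with the same covectors and the same
speeds. So the torus is flat and totally geodesic for $g_{t,\delta}$. Since
$\nu x=0$ on $\Sigma$, its tangent plane is the plane (\ref{planes}) with $Y=U=0$.
\smallskip

{\em Proof of Lemma \ref{lemma-1} in Case II}. Let
$P=\mathrm{span}\{x,X\}=\mathrm{span}\{y,V\}$. Consider the orthogonal map which is
$1$ on $P$ and $-1$ on $P^\perp$. Acting diagonally, it is an isometry of
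$g_{t,\delta}$, because either $e\in P$ or $\delta=0$. Its fixed point set
$$T_P=(S^n\cap P)\times(S^n\cap P)$$
is totally geodesic. The tangent planes of $T_P$ are dual to the planes of
covectors with $p,q\in P$. At $(x,y)$ this is the plane (\ref{planes}) with
$Y=U=0$.

Let $\theta_1,\theta_2$ be angle coordinates on $T_P$, taken with the same
orientation of $P$, and let $p_1,p_2$ be their momenta. By Lemma
\ref{lemma-W}(1), the restriction of $\cH_{t,\delta}$ to covectors with
$p,q\in P$ is
\begin{equation}\label{torus}
(p_1+\psi(\theta_1)\,p_2)^2+(1-t^2)\,p_2^2 .
\end{equation}
The corresponding metric is flat, since the orthonormal fields
$\partial_{\theta_1}+\psi(\theta_1)\partial_{\theta_2}$ and
$\sqrt{1-t^2}\,\partial_{\theta_2}$ commute. So $F=0$ and $dF=0$ in this case too.
\smallskip

{\em Proof of Lemma \ref{lemma-1} in Case III}. First we show that
\begin{equation}\label{first}
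\partial_\delta F(\sigma,t,0)=0\qquad\mbox{for }\sigma\in\cZ_1
\mbox{ and all small }t.
\end{equation}
By Case II and Lemma \ref{lemma-flat}, the tangent plane of $T_P$ is a critical
point of the sectional curvature of $g_{t,0}$. So the derivative in (\ref{first})
may be computed on this fixed plane. The second fundamental form of $T_P$ is
$O(\delta)$. By the Gauss equation, the derivative is the first variation of the
intrinsic curvature of $T_P$.

The first variation of the induced metric is determined by the restriction of
$\partial_\delta\cH_{t,\delta}$ to the covectors that are $g_{t,0}$--dual to
tangent vectors of $T_P$. These are the covectors with $p,q\in P$, and on them
formula (\ref{torus}) holds for every $P$. Thus the induced metrics agree to first
order in $\delta$ with a family of flat metrics. This proves (\ref{first}).
\smallskip

Next we expand $F$ at $t=\delta=0$, on all of $\cN$. Let $O_j$ denote terms of
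order at least $j$ in the variables $t,\delta,Y,U$.

The cometric $|p+\psi\,\nu x|^2+|q|^2$ is that of a connection metric. The first
projection is a Riemannian submersion onto the unit sphere, and its fibers are
totally geodesic unit spheres. The horizontal lift of $X$ is
$X^h=(X,\psi\,(x\wedge X)y)$, and the vectors dual to (\ref{planes}) are $X^h+U$
and $Y^h+V$. With $\xi$ held constant, O'Neill's tensor $A$ satisfies
$$2\la A_{X^h}N^h,V\ra=d\bigl(\psi\,\xi(x,dx)\bigr)(X,N)+O_2=\la f,N\ra+O_2$$
for $N\perp x,X$, where
\begin{equation}\label{f}
f=2\psi a+\psi'b-\delta s\,e^\perp .
\end{equation}
By (\ref{flow}),
\begin{equation}\label{fprime}
f'=3\psi'a+(\psi''-2\psi)\,b .
\end{equation}
O'Neill's formulas for totally geodesic fibers (\cite{Besse}, Theorem 9.28) give
\begin{eqnarray*}
R(X^h,V,V,X^h)&=&|A_{X^h}V|^2\ =\ \tfrac14|f|^2+O_3,\\
R(X^h,V,Y^h,X^h)&=&\pm\la(\nabla_{X^h}A)_{X^h}Y^h,V\ra
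\ =\ \pm\tfrac12\la f',Y\ra+O_3,\\
R(X^h,V,V,U)&=&0 .
\end{eqnarray*}
The sign will not matter. The terms quadratic in $(Y,U)$ differ by $O_3$ from
their value $|Y|^2+|U|^2$ for the product metric. The remaining part
$-t^2|\nu x|^2+t\delta W$ of (\ref{metric}) is itself of order two, so to this
order it contributes only through the first variation (\ref{L}). Altogether,
$$K=|Y|^2+|U|^2\pm\la f',Y\ra+\tfrac14|f|^2-t^2L(|\nu x|^2)+t\delta L(W)+O_3 .$$
Minimizing over $Y$ and $U$, we obtain
\begin{equation}\label{second}
F=\tfrac14\bigl(|f|^2-|f'|^2\bigr)-t^2L(|\nu x|^2)+t\delta\,L(W)+O_3 .
\end{equation}

We read off three facts from (\ref{f}), (\ref{fprime}) and (\ref{second}).
\begin{description}
\item{\rm (a)} $F$ has no terms of order zero or one in $(t,\delta)$, anywhere on
$\cN$.
\item{\rm (b)} On $\cZ_1$, where $a=b=0$ and $s=\pm1$, the coefficient of
$\delta^2$ is $\frac14r^2$.
\item{\rm (c)} Up to terms quadratic in $(a,b)$, the coefficient of $t\delta$ is
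$L(W)-s\la a,e\ra$. By Lemma \ref{lemma-W}(3), it vanishes to second order on
$\cZ_1$.
\end{description}

Now let $\cZ_1^0=\cZ_1\cap\{r=0\}$. A rotation through the angle $\arcsin r$ moves
$P$ to a plane containing $e$. Hence every $\sigma\in\cZ_1$ lies within distance
$Cr$ of $\cZ_1^0$, measured in $\cZ_1$.

By Case II and (\ref{first}), on $\cZ_1$ we can write
$F=\delta^2F_2(\sigma,t,\delta)$ with $F_2$ smooth. By Case II, $F_2$ vanishes to
second order on $\cZ_1^0$ for all $t$ and $\delta$. The same is then true of its
derivatives in $t$ and $\delta$, which are therefore bounded by $Cr^2$. Together
with (b), this proves (\ref{value}).

Similarly, at the points of $\cZ_1$ we can write
$dF=\delta\,\Lambda(\sigma,t,\delta)$, where $\Lambda$ is a smooth section of
$T^*\cN|_{\cZ_1}$. It vanishes on $\cZ_1^0$ for all $t$ and $\delta$. So its first
and second derivatives in these parameters are bounded by $Cr$. By (a) and (c),
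$$\Lambda(\sigma,0,0)=0\qquad\mbox{and}\qquad\partial_t\Lambda(\sigma,0,0)=0 .$$
Taylor's formula gives $|\Lambda|\leq Cr(t^2+|\delta|)$, which is
(\ref{gradient}). Lemma \ref{lemma-1} is proved. \hfill$\diamondsuit$
\smallskip

Since the zero curvature planes are known explicitly, one more Cheeger deformation
shrinks the set of points where they occur.

\begin{proposition}\label{prop-1}
For $n\geq3$, the manifolds $S^n\times S^n$ and $S^n\times\mathbb{RP}^n$ have
metrics whose sectional curvature is positive outside a compact set of codimension
two.
\end{proposition}

\begin{proof}
Write $\mathfrak{so}(n+1)=\mathfrak{k}+\mathfrak{p}$, where
$\mathfrak{k}=\mathfrak{so}(n)$ annihilates $e$. Deform a metric of Theorem
\ref{main} by $\mathrm{SO}(n)$. The result is still invariant under $\iota$. By
(\ref{cheeger}) it has nonnegative curvature, and its zero curvature planes come
from those of Theorem \ref{main}.

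A plane of type (2) can survive only if the $\mathfrak{k}$--parts of $x\wedge X$
and $y\wedge V$ commute. These two bivectors commute, so their
$\mathfrak{p}$--parts must then commute as well. This means that $(x\wedge X)e$
and $(y\wedge V)e$ are linearly dependent. They lie in orthogonal planes, so one of
them is zero, and $e$ is orthogonal to $x$ or to $y$. Thus zero curvature is
confined to
$$\{\la x,y\ra=\la e,x\ra=0\}\ \cup\ \{\la x,y\ra=\la e,y\ra=0\}\ \cup\
\{x\wedge y\wedge e=0\}.$$
These sets have codimensions $2$, $2$ and $n-1$.
\end{proof}

\section{The Remaining Zero Curvature Cannot Be Removed Invariantly}\label{sec5}

Each of the two symmetries in Theorem \ref{main} gives an obstruction to strictly
positive curvature.

\begin{proposition}\label{prop-2}
Let $n\geq3$.
\begin{description}
\item{\rm (1)} No metric on $S^n\times S^n$ that is invariant under the diagonal
$\mathrm{O}(n)$ has strictly positive sectional curvature.
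\item{\rm (2)} If $n$ is odd, then $S^n\times\mathbb{RP}^n$ is almost positively
curved but has no metric of strictly positive sectional curvature.
\end{description}
\end{proposition}

\begin{proof}
Wilking's connectedness theorem \cite{W2} states that the inclusion of a compact
totally geodesic submanifold of codimension $j$ in a compact positively curved
manifold of dimension $d$ is $(d-2j+1)$--connected. A reflection in
$\mathrm{O}(n)$ has fixed point set $S^{n-1}\times S^{n-1}$. For a positively
curved invariant metric, its inclusion would be $(2n-3)$--connected. As
$n-1<2n-3$, it would induce an isomorphism on $\pi_{n-1}$. The two groups are
$\mathbb{Z}^2$ and $0$, which proves (1).

The metrics of Theorem \ref{main} descend to $M/\iota=S^n\times\mathbb{RP}^n$.
For odd $n$ this manifold is orientable, even dimensional and not simply
connected. So (2) follows from Synge's theorem.
\end{proof}

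\end{document}
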